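\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\def\Z{\mathbb Z}\def\R{\mathbb R}\def\E{\mathbb E}
\def\cF{\mathcal F}\def\cT{\mathcal T}\def\cM{\mathcal M}\def\cW{\mathcal W}
\def\br{\mathbf r}\def\be{\mathbf e}\def\eps{\varepsilon}
\def\vol{\operatorname{vol}}\def\diam{\operatorname{diam}}\def\supp{\operatorname{supp}}

\title{Partial mixing at small scales implies Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be an ergodic SRB measure of a $C^{1+\alpha}$ diffeomorphism $f$. We prove that $(f,\mu)$ is Bernoulli up to a finite period provided that, for infinitely many $n$, the law of $(x,f^nx)$ observed with precision $e^{-\eps n}$ shares a fixed positive mass with $\mu\times\mu$. If the center grows slowly, subexponential rates of mixing suffice. The assumption on the measure cannot be dropped: we construct a $C^\infty$ diffeomorphism of zero topological entropy with a non-atomic measure that is exponentially mixing of all orders.
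\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $f$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold $M$ and let $\mu$ be an invariant probability measure. Fix an integer $\br\ge1$ and put
\[
c_n=\sup\Big\{\Big|\int\phi\cdot\psi\circ f^n\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\Big|:\ \|\phi\|_{C^\br},\|\psi\|_{C^\br}\le1\Big\}.
\]
The system is \emph{exponentially mixing} if $c_n=O(e^{-\eta n})$ for some $\br$ and some $\eta>0$. Dolgopyat, Kanigowski and Rodriguez Hertz \cite{DKRH} proved that this implies the Bernoulli property when $\mu$ is smooth. Maldonado \cite{Mal} extended their theorem to SRB measures.

We call $\mu$ \emph{SRB} if its conditional measures on unstable manifolds are absolutely continuous, with no condition if there is no positive exponent. Absolutely continuous invariant measures are SRB. We say that $(f,\mu)$ is \emph{Bernoulli with period $p$} if there is a set $M_0$ such that $M_0,\dots,f^{p-1}M_0$ partition $M$ mod $0$ and $f^p|_{M_0}$ is isomorphic to a Bernoulli shift, possibly the trivial one. For a finite partition $Q$ define the \emph{overlap}
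\[
\omega_n(Q)=\sum_{A,B\in Q}\min\{\mu(A\cap f^{-n}B),\ \mu(A)\mu(B)\}.
\]
It is the mass common to the law of $(Q(x),Q(f^nx))$ and the product law.

\begin{theorem}\label{main}
Let $\mu$ be an ergodic SRB measure. Suppose that there are $\eps,\theta>0$, times $n_k\to\infty$ and finite partitions $Q_k$ with
\[
\diam Q_k\le e^{-\eps n_k},\qquad \omega_{n_k}(Q_k)\ge\theta .
\]
Then $(f,\mu)$ is Bernoulli with period $p\le1/\theta$. In particular it is Bernoulli if $\theta>1/2$ or if it is weakly mixing.
\end{theorem}

Exponential mixing gives overlaps tending to $1$ (Lemma \ref{corr}). Theorem \ref{main} needs no rate of convergence, and not even convergence. For example, a one-sided bound $\mu(A\cap f^{-n_k}B)\le K\mu(A)\mu(B)$ for $A,B\in Q_k$ is enough, with $\theta=1/K$. Periodic orbits show that the bound on $p$ is optimal.

The scale that matters is dictated by the growth in the center. Let $E^u$ and $E^{cs}$ be the sums of the Oseledets spaces with positive and with non-positive exponents. For $\Lambda\ge T$, call $x$ \emph{$(T,\Lambda)$-regular} if for all $0\le i\le j\le T$ the two projections of the splitting $E^u\oplus E^{cs}$ at $f^ix$ have norm at most $\Lambda$, and
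\[
\|Df^{j-i}|E^{cs}(f^ix)\|\le\Lambda,\qquad \|Df^{i-j}|E^u(f^jx)\|\le\Lambda .
\]

\begin{theorem}\label{scale}
For every ergodic SRB measure $\mu$ there is $C_0=C_0(f,\mu)$ with the following property. Suppose that $n_k\geq 1$, $T_k/n_k\to\infty$, and the measure of the set of $(T_k,\Lambda_k)$-regular points tends to $1$. If there are finite partitions with $\diam Q_k\le\Lambda_k^{-C_0}$ and $\omega_{n_k}(Q_k)\ge\theta>0$, then $(f,\mu)$ is Bernoulli with period $p\le1/\theta$.
\end{theorem}

\begin{corollary}\label{rates}
An SRB measure is Bernoulli in each of the following cases.
\begin{enumerate}
\item[(a)] For some $\eta>0$ we have $c_n\le e^{-\eta n}$ for infinitely many $n$.
\item[(b)] $f$ is partially hyperbolic with one-dimensional center, and $c_n=O(e^{-n^\gamma})$ for some $\gamma>1/2$.
\item[(c)] $f$ is partially hyperbolic, $\sup\|Df^n|E^c\|=O(n^d)$ as $n\to+\infty$, and $c_n=O(n^{-A})$ for a sufficiently large $A=A(f,\mu,\br,d)$.
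\end{enumerate}
\end{corollary}

One would like to remove the assumption on $\mu$ altogether. Question 1.4 of \cite{DKRH} (we use the numbering of the first arXiv version) asks whether exponential mixing of a non-atomic measure forces positive topological entropy, positive metric entropy, the $K$-property, or the Bernoulli property. All four answers are negative.

\begin{theorem}\label{example}
There is a $C^\infty$ diffeomorphism $F$ of $S^2\times S^1$ with zero topological entropy and a non-atomic invariant measure $\mu$ which is exponentially mixing of all orders. That is, for every $q\ge2$ there are $C,\eta>0$ such that for $n_1<\dots<n_q$
\[
\Big|\int\prod_{i=1}^q\phi_i\circ F^{n_i}\,d\mu-\prod_{i=1}^q\int\phi_i\,d\mu\Big|\le Ce^{-\eta\min_i(n_{i+1}-n_i)}\prod_{i=1}^q\|\phi_i\|_{C^1}.
\]
\end{theorem}

Dimension three is the lowest possible. Indeed, a non-atomic exponentially mixing measure has a positive and a negative exponent, by \cite[Proposition 1.3]{DKRH} applied to $f^{\pm1}$. On a surface this gives a horseshoe \cite{Kat}.

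\subsection{Broader context}
Ergodic SRB measures without zero exponents are Bernoulli up to a period \cite{Pes,Led}. With zero exponents, no fixed polynomial rate of mixing implies the Bernoulli property in all dimensions \cite{DDKN}. Since \cite{DKRH}, two classes of skew products have been treated. Doucette \cite{Dou} considered $PSL_2(\R)$ cocycles with a non-zero exponent over an exponentially mixing base; Corollary \ref{skew} below extends this to all exponentially mixing group actions in the fiber. Dong and Qiao \cite{DQ} considered $\R^k$ cocycles over Gibbs measures. Their measures need not be SRB, and their result is not covered here. Neither is the second theorem of \cite{Mal}, on limits of volume.

Corollary \ref{rates} answers Question 1.6 of \cite{DKRH}, on the optimal rate, only under assumptions on the center. We have not been able to settle the following.

\begin{question}
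Does $c_n=O(e^{-n^\gamma})$, for some $\gamma<1$, imply the Bernoulli property for every volume preserving diffeomorphism?
\end{question}

\subsection{Outline of the proof}
The main new step is Theorem \ref{process}, on stationary processes. It says that a positive overlap between the past and a block $[n,T)$ with $T\gg n$ implies the Bernoulli property up to a period. For $T=\infty$ this is the zero--one law for absolute regularity of Bradley and Berbee \cite{Bra,Ber}. With a finite horizon we cannot pass to a tail $\sigma$-field. Instead, Ramsey's theorem gives a time scale at which two pasts predict either almost the same future or almost disjoint futures, and at which this relation changes slowly along orbits. A slowly changing relation has little entropy, so we can condition on it at almost no cost. This allows us to reduce the $\bar d$ distance between futures by a fixed factor, repeatedly.

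The geometric step shows that very close unstable plaques produce almost the same distribution of itineraries. This idea, and the principle that exponential closeness beats subexponential growth, come from \cite{DKRH}. Cells with thin boundaries were used for SRB measures in \cite{Mal}. We compare plaques one itinerary at a time, so no fake foliation has to be constructed.

For Theorem \ref{example} we repeatedly replace independent blocks of a process by words of an error-correcting type of code. This lowers the entropy but cannot be detected in a few short windows. Zero entropy processes with $k$-wise independent coordinates go back to Flaminio \cite{Fla}; we need independence of long windows across gaps of proportional length. The codes are positioned using the coloring of Holroyd and Liggett \cite{HL}.

\subsection{Layout of the paper}
Section \ref{prel} collects the background. Sections \ref{secproc}--\ref{secmain} prove Theorems \ref{main} and \ref{scale}, and Section \ref{secrates} gives the applications. Section \ref{secex}, which is independent of the others, proves Theorem \ref{example}.

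\section{Preliminaries}\label{prel}

For probability measures, $\|\cdot\|$ denotes the total variation distance, normalized to be at most $1$.

\subsection{Pesin theory}
Let $\mu$ be ergodic. We use the following standard facts. See \cite{BP} for the first two and \cite[Proposition 3.1]{LS} for the third.
\begin{enumerate}
\item[(P1)] For each $\delta>0$ there is a measurable $K$ with $K(f^{\pm1}x)\le e^\delta K(x)$ which bounds the two projections at $x$ and the numbers $e^{-\delta j}\|Df^j|E^{cs}(x)\|$ and $\|Df^{-j}|E^u(x)\|$, $j\ge0$. Hence for each $\delta>0$ the measure of the set of $(T,e^{\delta T})$-regular points tends to $1$ as $T\to\infty$.
\item[(P2)] There are $a\in(0,\alpha]$, $\lambda>0$ and Borel sets $\Gamma_\ell$, increasing to a set of full measure, on which $E^u$ is $a$-H\"older with constant $\ell$. Each $x\in\Gamma_\ell$ has a local unstable manifold $W(x)$. In the chart $\exp_x$ it is the graph of a $C^1$ map $\psi$ from the ball of radius $1/\ell$ in $E^u(x)$ to $E^u(x)^\perp$, with $\psi(0)=0$ and $\|D\psi(v)\|\le\ell\|v\|^a$. For $y\in W(x)$ and $j\ge0$ we have $d(f^{-j}x,f^{-j}y)\le\ell e^{-\lambda j}d(x,y)$.
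\item[(P3)] There is a measurable partition $\xi$, refined by $f^{-1}\xi$, such that for a.e.\ $x$ the atom $\xi(x)$ is a relatively compact neighborhood of $x$ in its unstable leaf.
\end{enumerate}
If $E^u=0$, leaves are points and leaf volume is the counting measure. Conditional measures on the atoms of a partition $\zeta$ are written $\mu^\zeta_x$.

\subsection{Partitions with thin boundaries}
Embed $M$ isometrically in $\R^N$. For a partition $S$, let $\partial_tS$ be the set of points within distance $t$ of an atom other than their own.

\begin{lemma}\label{grid}
For each $r\in(0,1)$ there is a cubical grid in $\R^N$ inducing a partition $S$ of $M$ with $\diam S\le r$ and at most $Cr^{-N}$ atoms, such that for all $t>0$ the $t$-neighborhood of the faces of the grid has measure at most $C(t/r)^{1/2}$. In particular $\mu(\partial_tS)\le C(t/r)^{1/2}$. Here $C$ depends only on $M\subset\R^N$.
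\end{lemma}

\begin{proof}
Take a grid of side $cr$, with $c$ small, and translate it uniformly at random. Let $b(t)$ be the measure of the $t$-neighborhood of its faces. Then $\E\, b(t)=O(t/r)$, so $\sum_{j\ge0}2^{j/2}b(2^{-j}r)$ has bounded expectation. Choose a translate for which this sum is at most its expectation.
\end{proof}

Call a finite partition $P$ \emph{thin} if $\mu(\partial_tP)=O(\sqrt t)$. Joins of thin partitions are thin, so there is an increasing sequence of thin partitions with diameters tending to $0$.

Let $P$ be thin. By Borel--Cantelli, a.e.\ $x$ satisfies $f^{-j}x\notin\partial_{e^{-\lambda j/2}}P$ for all large $j$. By (P2), the past $P^-=\bigvee_{j\ge1}f^jP$ is then constant near $x$ in its leaf, as in \cite{OW}. Thus $\xi\vee P^-$ again satisfies (P3). Given $P$, we may therefore assume, after shrinking the sets $\Gamma_\ell$, that
\begin{equation}\label{xi}
\xi\text{ refines }P^-,\qquad \xi(x)\cap B(x,1/\ell)=W(x)\cap B(x,1/\ell)\quad\text{for }x\in\Gamma_\ell .
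\end{equation}

\subsection{The Bernoulli property}
The $\bar d$ distance between two laws on words of length $L$ is the minimum, over couplings, of the expected proportion of places where the words differ. It is a metric, it is convex, and it is at most the total variation distance. A finite-valued stationary process is \emph{very weak Bernoulli} if the expected $\bar d$ distance between the law of the first $L$ symbols given the past and their unconditional law tends to $0$ as $L\to\infty$. We use two theorems of Ornstein \cite{Orn}: such a process is Bernoulli, and a system generated by an increasing sequence of Bernoulli factors is Bernoulli.

\section{A zero--one law with finite horizon}\label{secproc}

Let $\nu$ be an ergodic measure for the shift $\sigma$ on $\Omega=\mathcal A^\Z$, with $\mathcal A$ finite. Let $\cF$ be the $\sigma$-field of the coordinates $x_i$, $i<0$. Let $\nu_x$ be the conditional measures given $\cF$, and let $\cT$ be the tail $\sigma$-field of the past. For a finite interval $I\subset[0,\infty)$, let $p^I_x$ and $p^I$ be the laws of the word on $I$ under $\nu_x$ and $\nu$. Put
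\[
O(I)=1-\int\|p_x^I-p^I\|\,d\nu(x).
\]

\begin{theorem}\label{process}
Suppose that $n_k\ge1$, $T_k/n_k\to\infty$ and $\liminf_k O([n_k,T_k))\ge\theta>0$. Then $\cT$ consists of $p\le1/\theta$ atoms, cyclically permuted by $\sigma$, and $\sigma^p$ is Bernoulli on each atom.
\end{theorem}

\subsection{The tail is finite}
Let $Z$ be a finite $\cT$-measurable partition, viewed as a random variable, and let $\eta>0$. Choose a function $\tilde Z$ of $x_{[-m,m]}$ that equals $Z$ with probability at least $1-\eta$. For large $k$ and $t=n_k+m$, the variable $Z\circ\sigma^t$ is $\cF$-measurable and $\tilde Z\circ\sigma^t$ depends only on the word on $[n_k,T_k)$. They agree with probability at least $1-\eta$. Under the product of their laws they agree with probability at most $\sum_i\nu(Z_i)^2+\eta$.

Hence $\sum_i\nu(Z_i)^2\ge\theta$ for every $Z$, and so $\cT$ has an atom. By ergodicity it consists of $p$ cyclically permuted atoms, and $1/p\ge\theta$.

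\subsection{A slowly changing relation}
Write $\hat\sigma=\sigma\times\sigma$.

\begin{lemma}\label{flag}
For each $\delta\in(0,1/2)$ there are arbitrarily large $t\equiv1\pmod p$, with an integer $s\le\delta t$ and an $\cF\otimes\cF$-measurable $e:\Omega^2\to\{0,1\}$, such that
\begin{enumerate}
\item[(i)] $\int e\,d(\nu\times\nu)\ge\theta^2/2$;
\item[(ii)] $(\nu\times\nu)(e\ne e\circ\hat\sigma^t)\le\delta$;
\item[(iii)] $\|p_x^{[s,t)}-p_z^{[s,t)}\|\le\delta$ whenever $e(x,z)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For probability vectors $a,b$ put
\[
H(a,b)=\sum_w\frac{2a_wb_w}{a_w+b_w},\qquad \ell_{a,b}(w)=\frac{a_w}{a_w+b_w},
\]
omitting indices with $a_w+b_w=0$. The function $H$ is jointly concave, and
\begin{gather}
1-\|a-b\|\le H(a,b)\le2(1-\|a-b\|),\label{H1}\\
1-H(a,b)=\sum_w\ell_{a,b}(w)(a_w-b_w)=\sum_w\frac{(a_w-b_w)^2}{2(a_w+b_w)}\ge\|a-b\|^2.\label{H2}
\end{gather}
Also $H(a,b)=2-2\|\ell_{a,b}\|^2_{L^2(a+b)}$. If $a',b'$ are the images of $a,b$ under a map $\varphi$, then $\ell_{a',b'}\circ\varphi$ is a conditional expectation of $\ell_{a,b}$, so
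\begin{equation}\label{H3}
H(a',b')-H(a,b)=2\|\ell_{a,b}-\ell_{a',b'}\circ\varphi\|^2_{L^2(a+b)} .
\end{equation}

Put $H_I(x,z)=H(p^I_x,p^I_z)$ and $h(I)=\int H_I\,d(\nu\times\nu)$. By \eqref{H3}, $H_I$ decreases as $I$ grows. We have $h(I)\ge O(I)^2$: integrate the inequality
\[
H_I(x,z)\ge\sum_w\frac{\min(p^I_x(w),p^I(w))\,\min(p^I_z(w),p^I(w))}{p^I(w)}
\]
and apply Cauchy--Schwarz. Finally, $p_x^{I+t}=\int p^I_{\sigma^ty}\,d\nu_x(y)$, so concavity gives
\begin{equation}\label{H4}
H_{I+t}\ge\E[H_I\circ\hat\sigma^t\mid\cF\otimes\cF].
\end{equation}

\emph{Choice of the scale.} Fix a small $\eta>0$ and a large $K\equiv1\pmod p$ with $K\ge1/\delta$. Let $m_i=K^im_0$ for $0\le i\le R$, where $m_0\in[n_k,n_k+p)$ and $m_0\equiv1\pmod p$. Color the pair $i<j$ by $\lfloor h([m_i,m_j))/\eta\rfloor$. For $R=R(\eta)$ large, Ramsey's theorem gives four of the $m_i$, say $s<t<s'<t'$, all of whose pairs have the same color. For large $k$ we have $m_R\le T_k$, and $h([s,t))\ge\theta^2-\eta$. Put
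\[
I_0=[s,t'),\qquad I_1=[s,t),\qquad I_2=[s+t,t'),\qquad B=H_{[s,t'-t)} .
\]
Write $\approx$ when the $L^1$ norm of the difference is bounded by a function of $\eta$ that tends to $0$ with $\eta$. Since $I_1\subset[s,t'-t)\subset I_0$ and $[s',t')\subset I_2\subset I_0$, monotonicity and the choice of color give
\[
H_{I_0}\approx H_{I_1}\approx H_{I_2}\approx B .
\]

\emph{Almost invariance.} Let $\bar B=\E[B\circ\hat\sigma^t\mid\cF\otimes\cF]$. By \eqref{H4}, $\bar B\le H_{I_2}$, and $\int\bar B=\int B$. Thus $\bar B\approx H_{I_2}\approx B$. Since $\|B\circ\hat\sigma^t-\bar B\|_2^2=\|B\|_2^2-\|\bar B\|_2^2$, we obtain
\begin{equation}\label{inv}
B\circ\hat\sigma^t\approx B .
\end{equation}

\emph{Dichotomy.} Draw the coordinates of $x$ and $z$ before time $t$ from $\nu\times\nu$. Given these, draw the words $x_{I_2},z_{I_2}$ from a maximal coupling of their conditional laws. By \eqref{H1}, the two words agree with conditional probability at least $\frac12B\circ\hat\sigma^t$.

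Let $\ell_i$ be the function $\ell_{a,b}$ for $a=p_x^{I_i}$, $b=p_z^{I_i}$. Applying \eqref{H3} to $I_1\subset I_0$ and to $I_2\subset I_0$ gives $\ell_1(x_{I_1})\approx\ell_2(x_{I_2})$, and likewise for $z$. So $D=\ell_1(x_{I_1})-\ell_1(z_{I_1})$ has small $L^1$ norm on the event $x_{I_2}=z_{I_2}$. Since $D$ depends only on coordinates before time $t$, this gives $(B\circ\hat\sigma^t)\,D\approx0$. By \eqref{inv}, $H_{I_1}D\approx0$. By \eqref{H2}, $\E[D\mid\cF\otimes\cF]=1-H_{I_1}$. Therefore
\[
H_{I_1}(1-H_{I_1})\approx0 .
\]
Let $e$ be the indicator of $\{H_{I_1}\ge1-\delta^2\}$. Then (iii) follows from \eqref{H2}. Moreover $|e-H_{I_1}|\le\delta^{-2}H_{I_1}(1-H_{I_1})$. If $\eta$ is small in terms of $\delta$ and $\theta$, this gives (i), and with \eqref{inv} it gives (ii).
\end{proof}

\subsection{Improving a coupling}
Let $\bar d_L(x,x')$ be the $\bar d$ distance between $p_x^{[0,L)}$ and $p_{x'}^{[0,L)}$. Write $x\sim x'$ if $x$ and $x'$ lie in the same atom of $\cT$. Call $d>0$ \emph{admissible} if for every $\eta>0$ there are $L$ and an $\cF$-measurable $u:\Omega\to[0,\infty]$ with $\int u\,d\nu\le\eta$ such that
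\begin{equation}\label{adm}
\bar d_L(x,x')\le d+u(x)+u(x')\qquad\text{for all }x\sim x'.
\end{equation}
Exceptional null sets are absorbed by putting $u=\infty$ there. Clearly $1$ is admissible.

Coupling $J$ successive blocks of length $L$ optimally turns \eqref{adm} into the same inequality for any length in $[JL,(J+1)L)$, with $u$ replaced by $J^{-1}+J^{-1}\sum_{j<J}\E[u\circ\sigma^{jL}\mid\cF]$. So if $d$ is admissible, then for each $\eta$ every sufficiently large $L$ can be used.

\begin{lemma}\label{improve}
If $d\le1$ is admissible, so is $(1-\theta^4/4)d$.
\end{lemma}

\begin{proof}
Fix a small $\delta$. Take $t,s,e$ from Lemma \ref{flag}, with $t$ so large that \eqref{adm} holds for $L=t$ with $\int u\le\delta$. Let $J$ be a large multiple of $p$. For now fix $z\in\Omega$, and put
\[
e_j(x)=e(\sigma^{jt}x,\sigma^{jt}z),\qquad \be=(e_0,\dots,e_{J-1}).
\]
Let $X_j$ be the word on $[jt,(j+1)t)$ and let $\cF_j$ be generated by the coordinates before $jt$. Let $\Delta_j$ be the total variation distance between the law of $X_j$ given $\cF_j$ and its law given $\cF_j$ and $\be$.

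We estimate $\Delta_j$ by entropy, in the spirit of Marton's coupling argument \cite{Mar}. Let $\mathsf h$ be the binary entropy function. Pinsker's inequality and the chain rule for mutual information give
\[
2\sum_{j<J}\int\Delta_j^2\,d\nu\le\sum_{j<J}I(X_j;\be\mid\cF_j)\le\operatorname{Ent}(\be)\le1+\sum_{j<J-1}\mathsf h\big(\nu(e_j\ne e_{j+1})\big).
\]
Averaging over $z$, and using (ii) and the concavity of $\mathsf h$, we get
\begin{equation}\label{Delta}
\frac1J\sum_{j<J}\iint\Delta_j\,d\nu\,d\nu(z)\le\big(\mathsf h(\delta)+1/J\big)^{1/2}.
\end{equation}

Given $x\sim x'$, we construct continuations $y,y'$ of their pasts, with laws $\nu_x,\nu_{x'}$. First draw the vectors $\be(y)$ and $\be(y')$ \emph{independently}. Then draw the blocks $X_j(y),X_j(y')$ for $j=0,1,\dots$ in turn. Each block is drawn from its conditional law given its own earlier coordinates and its own vector $\be$, and the two are coupled optimally for $\bar d$. The conditional expected proportion of disagreements in block $j$ is at most
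\[
\bar d_t(\sigma^{jt}y,\sigma^{jt}y')+\Delta_j(y)+\Delta_j(y').
\]
If $e_j(y)=e_j(y')=1$, the first term is at most $s/t+2\delta\le3\delta$, by (iii) and the triangle inequality through $\sigma^{jt}z$. Otherwise we bound it by \eqref{adm}. Put $a_j=\E[e_j\mid\cF]$ and $U=J^{-1}\sum_j\E[\Delta_j+u\circ\sigma^{jt}\mid\cF]$. By the independence of the two vectors,
\begin{equation}\label{gain}
\bar d_{Jt}(x,x')\le d-\frac dJ\sum_{j<J}a_j(x)a_j(x')+3\delta+U(x)+U(x').
\end{equation}

Let $b_j=\E[e_j\mid\cT]$. Then $b_j(x)=b_j(x')$, so
\[
a_j(x)a_j(x')\ge b_j(x)^2-|a_j-b_j|(x)-|a_j-b_j|(x').
\]
By stationarity, $\iint|a_j-b_j|\,d\nu\,d\nu(z)$ is the mean over $z$ of the $L^1$ distance between the conditional expectations of $e(\cdot,z)$ given $\cF_{-j}$ and given $\cT$. It tends to $0$ as $j\to\infty$, by the reverse martingale theorem.

Next, $\int b_j(x)\,d\nu(z)$ is the mean of $e$ over $\Omega'\times\Omega$, where $\Omega'$ is the atom containing $\sigma^{jt}x$. As $t\equiv1\pmod p$ and $p$ divides $J$, all atoms occur equally often. So (i) and Cauchy--Schwarz give
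\[
\frac1J\sum_{j<J}\int b_j(x)^2\,d\nu(z)\ge\theta^4/4 .
\]
Integrating \eqref{gain} over $z$, we obtain \eqref{adm} for the length $Jt$ and the number $(1-\theta^4/4)d$, with the function
\[
u'=2\delta+\int\Big(U+\frac1J\sum_{j<J}|a_j-b_j|\Big)d\nu(z).
\]
By \eqref{Delta}, $\int u'\,d\nu$ is as small as we wish if we take $\delta$ small and then $J$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{process}]
By Lemma \ref{improve}, every $d>0$ is admissible. Let $\Omega_0$ be an atom of $\cT$. Average \eqref{adm} over $x,x'\in\Omega_0$, for $L$ a large multiple of $p$. By convexity of $\bar d$, the process generated by $x_{[0,p)}$ under $\sigma^p|_{\Omega_0}$ is very weak Bernoulli.
\end{proof}

\section{Comparison of nearby unstable plaques}\label{secgeo}

Let $\mu$ be an ergodic SRB measure, and let $T=T_k$ and $\Lambda=\Lambda_k$ be as in Theorem \ref{scale}. In this section and the next, $k$ is large and $o(1)$ refers to $k\to\infty$. Fix a thin partition $P$ and a partition $\xi$ satisfying (P3) and \eqref{xi}. Let $r=r_k\le\Lambda^{-10/a}$, and let $S$ be the join of $P$ with the partition of Lemma \ref{grid} for this $r$. Put
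\[
\zeta=\xi\vee S,\qquad \cW=\bigvee_{i=0}^Tf^{-i}S .
\]
Let $m_x$ be the normalized leaf volume on $\zeta(x)$.

\begin{proposition}\label{plaque}
There are sets $G=G_k$ with $\mu(G)\to1$ and measures $m_x^\circ\le m_x$, depending only on $\zeta(x)$, such that
\begin{enumerate}
\item[(a)] $\int\|\mu_x^\zeta-m_x\|\,d\mu\to0$ and $\int m^\circ_x(M)\,d\mu\to1$;
\item[(b)] if $x,x'\in G$ and $d(x,x')\le r^2$, then $m_{x'}(w)\ge m_x^\circ(w)$ for every $w\in\cW$.
\end{enumerate}
\end{proposition}

\begin{proof}
On a.e.\ atom of $\xi$ the conditional measure has an $L^1$ density with respect to leaf volume. As $\diam S\to0$, the averages of this density over the atoms of $S$ converge to it in $L^1$. This gives the first part of (a).

Put $\kappa=\Lambda^4r^a\le\Lambda^{-6}$ and $b=\Lambda^3\kappa r$, so that $r^2\le b\le r$. Let $E$ be the set of $(T,\Lambda)$-regular points $y\in\Gamma_\Lambda$ with $f^iy\notin\partial_bS$ for $0\le i\le T$. Since $\mu(\partial_bS)=O(\Lambda^{-3/2})$ and $T\le\Lambda$, we have $\mu(E)\to1$, and hence $\int m_x(E)\,d\mu\to1$. Choose $\eta_k\to0$ so that $G=\{x\in E:m_x(E)\ge1-\eta_k\}$ has measure tending to $1$.

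We claim that, uniformly in $x,x',w$ as in (b),
\begin{equation}\label{claim}
\vol(w\cap E\cap\zeta(x))\le(1+o(1))\vol(w\cap\zeta(x')).
\end{equation}
Summing over $w$ and exchanging $x$ and $x'$ then shows that $\vol\zeta(x)/\vol\zeta(x')=1+o(1)$. So the proposition follows with $m^\circ_x=(1-o(1))\,m_x|_E$.

\emph{Charts.} To prove \eqref{claim} we may assume that there is a point $y\in w\cap E\cap\zeta(x)$. Note that $S(x')=S(x)\supset w$, since $x\notin\partial_bS$. Use the exponential charts at the points $f^iy$, and split vectors as $v=v^u+v^{cs}$. In these charts $f$ is $v\mapsto A_iv+g_i(v)$, where $A_i=Df(f^iy)$ and $\|Dg_i\|\le\kappa$ on the ball of radius $2r$. Up to time $T$, the orbits of points of $w$ stay in the balls of radius $r$.

By (P2), within distance $10\Lambda r$ of $y$ the tangent spaces of $W(x)$ and $W(x')$ make an angle $O(\Lambda^2r^a)$ with $E^u(y)$. The projections at $y$ have norm at most $\Lambda$. Hence these discs contain the graphs of maps $\psi,\psi'$ from the ball of radius $4\Lambda r$ in $E^u(y)$ to $E^{cs}(y)$, with
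\[
\|D\psi\|,\|D\psi'\|\le\kappa,\qquad \sup\|\psi-\psi'\|\le20\kappa\Lambda r .
\]
The last bound uses $d(x,x')\le r^2$. By \eqref{xi}, $\zeta(x)$ and $\zeta(x')$ are the intersections of the two graphs with $S(x)$.

\emph{A linear estimate.} Suppose that $\delta_{i+1}=A_i\delta_i+\beta_i$ for $0\le i<j$, where $j\le T$. Solve for the $cs$ component forwards from time $0$, and for the $u$ component backwards from time $j$. Regularity of $y$ and $T\le\Lambda$ give
\begin{equation}\label{green}
\max_i\|\delta_i\|\le\Lambda\|\delta_0^{cs}\|+\Lambda\|\delta_j^u\|+\Lambda^3\max_i\|\beta_i\| .
\end{equation}
In particular, if $\|\beta_i\|\le\kappa\|\delta_i\|$ and $\|\delta_0^{cs}\|\le\kappa\|\delta_0^u\|$, then
\begin{equation}\label{cone}
\max_{i\le j}\|\delta_i\|\le2\Lambda\|\delta_j^u\| .
\end{equation}

\emph{Jacobians.} For a point $z$ of either graph whose orbit stays in the balls of radius $2r$, let $\Phi(z)\in E^u(f^Ty)$ be the $u$ component of $f^Tz$. Applying \eqref{cone} to the difference of two orbits shows that $\Phi$ is injective on $w\cap\zeta(x)$.

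Now apply \eqref{cone} to the images $\delta_i$ of a vector tangent to the graph at $z$. For each $i$ the map $\delta_0\mapsto\delta_i^u$ is an isomorphism, and $\|\delta^u_{i+1}-A_i\delta_i^u\|\le2\kappa\Lambda^2\|\delta_i^u\|$. So on both graphs the Jacobian of $\Phi$ with respect to leaf volume equals
\begin{equation}\label{jac}
(1+O(\kappa\Lambda^2))^{T+1}\,\big|\det Df^T|_{E^u(y)}\big|=(1+o(1))\,\big|\det Df^T|_{E^u(y)}\big| .
\end{equation}

\emph{Shadowing.} Let $z\in w\cap E\cap\zeta(x)$ have orbit $(v_i)$ in the charts. Consider the problem
\[
\delta_{i+1}=A_i\delta_i+g_i(v_i+\delta_i)-g_i(v_i),\qquad
\delta_0^{cs}=\psi'(v_0^u+\delta_0^u)-\psi(v_0^u),\qquad \delta_T^u=0 .
\]
Substitute a given sequence into the terms containing $g_i$ and $\psi'$, and solve the resulting linear problem. This defines a map on sequences of sup norm at most $40\kappa\Lambda^2r$. By \eqref{green}, its Lipschitz constant is at most $\kappa\Lambda^2+\kappa\Lambda^3\le1/2$, and it sends $0$ to a sequence of norm at most $20\kappa\Lambda^2r$. So it has a fixed point.

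We obtain a point $z'$ on the graph of $\psi'$ with $\Phi(z')=\Phi(z)$ and $d(f^iz,f^iz')<b$ for $0\le i\le T$. Since $z\in E$, the point $z'$ lies in $w$, and hence in $\zeta(x')$. Therefore
\[
\Phi(w\cap E\cap\zeta(x))\subset\Phi(w\cap\zeta(x')).
\]
Together with injectivity, \eqref{jac} and the area formula, this proves \eqref{claim}.
\end{proof}

\section{Proof of the main theorems}\label{secmain}

\begin{proof}[Proof of Theorem \ref{scale}]
Take $C_0=40/a$, and write $n=n_k$, $Q=Q_k$. Fix a thin partition $P$. We first verify the hypothesis of Theorem \ref{process} for the process generated by $P$.

We use Proposition \ref{plaque} at the two scales $r_1=\Lambda^{-10/a}$ and $r_2=r_1^2$, so that $\diam Q\le r_2^2$. Let $R$ be the partition $S$ at scale $r_2$, and let $\pi=(\mu(c))_{c\in R}$. Atoms of measure zero are ignored.

\emph{Step 1: from the cell at time $0$ to the unstable plaque.} We show that
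\begin{equation}\label{step1}
\int\big\|(\mu_x^\xi(f^{-n}c))_{c\in R}-\pi\big\|\,d\mu(x)\le1-\theta+o(1).
\end{equation}
In this step $\zeta,G,m_x,m_x^\circ$ refer to the scale $r_2$. Outside the set $\partial_{r_2^2}R$, of measure $o(1)$, the atom of $R$ is determined by the atom of $Q$. So the law of $(Q(x),R(f^nx))$ is within $1-\theta+o(1)$ of the product of its marginals.

Put $g_x(c)=m_x(f^{-n}c)$ and $g^\circ_x(c)=m^\circ_x(f^{-n}c)$. In each $q\in Q$ that meets $G$, choose a point $x_q\in q\cap G$. Fix $\delta>0$, let $\varphi(t)=\min\{1,(t-1)^+/\delta\}$, and put
\[
\tau(q,c)=\varphi\big(g_{x_q}(c)/\pi(c)\big),\qquad \tau^\circ_x(c)=\varphi\big(g^\circ_x(c)/\pi(c)\big),
\]
with $\tau(q,\cdot)=0$ if $q$ misses $G$. For $x\in q\cap G$, Proposition \ref{plaque}(b) gives $g_{x_q}\ge g_x^\circ$. Hence
\[
\tau(q,\cdot)\ge\tau^\circ_x,\qquad \sum_c\pi(c)\big(\tau(q,c)-\tau_x^\circ(c)\big)\le\delta^{-1}\big(1-m_x^\circ(M)\big).
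\]
The function $\tau^\circ_x$ depends only on $\zeta(x)$. So by Proposition \ref{plaque}(a), the mean of $\tau$ under the law of $(Q(x),R(f^nx))$ is at least $\int\sum_cg_x^\circ\tau^\circ_x\,d\mu-o(1)$. Its mean under the product law is at most $\int\sum_c\pi\tau_x^\circ\,d\mu+o(1)$. Since $0\le\tau\le1$ and $(t-1)\varphi(t)\ge(t-1)^+-\delta$, we conclude that
\[
\int\sum_c\big(g^\circ_x(c)-\pi(c)\big)^+d\mu(x)\le1-\theta+\delta+o(1).
\]
As $\delta$ is arbitrary, Proposition \ref{plaque}(a) gives \eqref{step1} with $\zeta$ in place of $\xi$. Since $\zeta$ refines $\xi$, convexity gives \eqref{step1} itself.

\emph{Step 2: from the cell at time $n$ to the itinerary.} Now let $\zeta,G,m_y$ refer to the scale $r_1$. Let $Y(y)$ be the $P$-itinerary of $y$ during $[0,T-n)$, and let $k_y$ be the law of $Y$ under $\mu_y^\zeta$. For $c\in R$, let $K(c)$ be the law of $Y$ under $m_{y_c}$ for some $y_c\in c\cap G$; choose $K(c)$ arbitrarily if $c$ misses $G$. Since $\diam R\le r_1^2$, Proposition \ref{plaque} gives
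\[
\int\|k_y-K(R(y))\|\,d\mu(y)\to0 .
\]
The partition $f^{-n}\zeta$ refines $\xi$, so the law of $Y\circ f^n$ under $\mu_x^\xi$ is $\int k_{f^ny}\,d\mu_x^\xi(y)$. On average over $x$, this is within $o(1)$ of $\sum_c\mu_x^\xi(f^{-n}c)K(c)$. Likewise, the law of $Y\circ f^n$ under $\mu$ is within $o(1)$ of $\sum_c\pi(c)K(c)$.

Markov kernels do not increase total variation, and $\xi$ refines $P^-$. So \eqref{step1} yields $O([n,T))\ge\theta-o(1)$ for the process generated by $P$.

\emph{Step 3: conclusion.} Apply Theorem \ref{process} to an increasing sequence of thin partitions $P_j$ with diameters tending to $0$. Their tail $\sigma$-fields increase and have at most $1/\theta$ atoms, so they are eventually constant, with $p\le1/\theta$ atoms. Let $M_0$ be one of these atoms. The partitions $\bigvee_{i<p}f^{-i}P_j$ generate an increasing sequence of Bernoulli factors of $f^p|_{M_0}$, and together they generate. Hence $f^p|_{M_0}$ is Bernoulli.
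\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\Lambda_k=e^{\eps n_k/C_0}$. By (P1), for each fixed $K$ the measure of the set of $(Kn_k,\Lambda_k)$-regular points tends to $1$. The same then holds for $T_k=K_kn_k$ if $K_k\to\infty$ slowly enough, and Theorem \ref{scale} applies.
\end{proof}

\section{Rates of mixing and skew products}\label{secrates}

\begin{lemma}\label{corr}
Let $\mu$ be any invariant measure, let $D=2N+4\br+1$, and let $Q$ be the partition of Lemma \ref{grid} with $r=\rho$. If $c_n\le\rho^D$, then $\omega_n(Q)\ge1-C\sqrt\rho$, where $C$ depends only on $M$ and $\br$.
\end{lemma}

\begin{proof}
Mollify the indicators of the cubes at scale $\rho^2$. We get a partition of unity on $M$ by $O(\rho^{-N})$ functions of $C^\br$ norm $O(\rho^{-2\br})$. These functions coincide with the indicators outside a set of measure $O(\sqrt\rho)$. Summing over pairs of cubes gives $1-\omega_n(Q)=O(\sqrt\rho+\rho^{-2N-4\br}c_n)$.
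\end{proof}

If $\omega_{n_k}(Q_k)\to1$ and $\diam Q_k\to0$, then correlations of continuous functions tend to $0$ along $(n_k)$. So in this case ergodicity is automatic, and our theorems give period $1$.

\begin{proof}[Proof of Corollary \ref{rates}]
Part (a) follows from Lemma \ref{corr} with $\rho=e^{-\eta n/D}$ and Theorem \ref{main}. For the other parts, Lemma \ref{corr} and Theorem \ref{scale} show that it suffices to find $T$ and $\Lambda$ with $T/n\to\infty$ and $c_n\le\Lambda^{-C_0D}$, such that the $(T,\Lambda)$-regular points have measure tending to $1$. In case (c) the center exponents are non-positive, and we take $T=n^2$ and $\Lambda=T^{d+1}$.

In case (b), the function $\phi=\log\|Df|E^c\|$ is H\"older, because the invariant bundles of a $C^{1+\alpha}$ partially hyperbolic map are H\"older. Mollifying $\phi$ at scale $c_n^{1/(4\br)}$ shows that its correlations are summable. Let $\chi=\int\phi\,d\mu$. The Birkhoff sums $S_j\phi$ have variance $O(j)$, so the Rademacher--Menshov inequality gives
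\[
\int\max_{j\le T}|S_j\phi-j\chi|^2\,d\mu=O(T\log^2T).
\]
Put $\Lambda=\exp(T^{1/2}\log^2T)$. With probability tending to $1$, the sum of $\phi-\chi$ over every subinterval of $[0,T]$ is at most $\frac12\log\Lambda$ in absolute value. The center lies in $E^{cs}$ if $\chi\le0$ and in $E^u$ if $\chi>0$. The other two bundles are uniformly hyperbolic, and the angles between the three bundles are bounded below. So in either case these points are $(T,\Lambda)$-regular. Take $T=\lfloor n^{1+\delta}\rfloor$ with $0<\delta<2\gamma-1$.
\end{proof}

Let a Lie group $G$ act smoothly on a closed manifold $Y$, preserving a smooth measure $\mu_Y$. Write $|h|$ for the distance from $h$ to the identity in an invariant Riemannian metric. The action is \emph{exponentially mixing} if the correlations of $C^\br$ functions under $h$ are $O(e^{-\eta|h|})$, in the sense of the definition of $c_n$.

\begin{corollary}\label{skew}
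Suppose that the action is exponentially mixing. Let $g$ be a $C^{1+\alpha}$ diffeomorphism of a closed manifold $X$, exponentially mixing for an absolutely continuous measure $\mu_X$. Let $\tau:X\to G$ be $C^{1+\alpha}$, and put $\tau_n(x)=\tau(g^{n-1}x)\cdots\tau(x)$. If $\lim|\tau_n(x)|/n>0$ almost everywhere, then $(x,y)\mapsto(gx,\tau(x)y)$ is Bernoulli for $\mu_X\times\mu_Y$.
\end{corollary}

\begin{proof}
Choose $c>0$ with $\mu_X(|\tau_n|\ge cn)\to1$. Let $Q^X,Q^Y$ be given by Lemma \ref{grid} with $r=e^{-\eps n}$ and $\eps$ small. By the proof of Lemma \ref{corr}, the law of $(Q^Y(y),Q^Y(\tau_n(x)y))$ is within $o(1)$ of the product law, uniformly over $x$ with $|\tau_n(x)|\ge cn$. Also $\omega_n(Q^X)\to1$ for $g$. Hence $\omega_n(Q^X\times Q^Y)\to1$ for the skew product, and Theorem \ref{main} applies.
\end{proof}

For example, take $Y=SL_d(\R)/\Gamma$ with $\Gamma$ cocompact, where the action is exponentially mixing \cite{KM}. Then every $C^{1+\alpha}$ cocycle with a positive Lyapunov exponent gives a Bernoulli skew product. The large deviation hypothesis of \cite[Section 10]{DKRH} is not needed.

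\section{Exponential mixing with zero entropy}\label{secex}

A stationary process on $\Z$ is \emph{$m$-dependent} if its restrictions to $(-\infty,a)$ and $[a+m,\infty)$ are independent. In that case an interval separated by at least $m$ sites from a set is independent of that set. For a shift-invariant measure $\nu$ on $\{\pm1\}^\Z$, let $h(\nu)$ be the \emph{topological} entropy of $\supp\nu$.

\begin{proposition}\label{symb}
There is a shift-invariant measure $\nu$ on $\{\pm1\}^\Z$ with $\nu(x_0=1)=1/2$ and $h(\nu)=0$ that has the following property. For each $q\ge2$ there is $K_q$ such that, for all $a\ge1$, the words on any $q$ intervals of length at most $a$, separated by at least $K_qa$ sites, are independent.
\end{proposition}

\subsection{Markers}
Holroyd and Liggett \cite{HL} constructed a stationary $1$-dependent process with values in $\{1,2,3,4\}$ in which neighboring values always differ. We use it to obtain markers whose range of dependence is proportional to their spacing.

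\begin{lemma}\label{markers}
For every power of two $L$ there is a stationary $30L$-dependent random set $\cM\subset\Z$ whose consecutive points are at distances in $[L,2L)$.
\end{lemma}

\begin{proof}
For $L=1$ take $\cM=\Z$. Given $\cM$ for $L$, color its points in order by an independent copy of the Holroyd--Liggett process. The colored set is stationary. It is also $30L$-dependent. Indeed, two half-lines that far apart have a point of $\cM$ between them. So, given $\cM$, their colors are independent, with laws depending only on the respective parts of $\cM$.

Keep the points whose color exceeds the colors of both neighbors. Consecutive kept points are between $2$ and $6$ steps apart in $\cM$, so their distance lies in $[2L,12L)$. Cut each such gap, starting from the left, into pieces of length $2L$ and a last piece of length in $[2L,4L)$. Whether a site belongs to the resulting set is determined by the colored set within distance $14L$. So the new set is $58L$-dependent, which completes the induction.
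\end{proof}

\subsection{Lowering the entropy}

\begin{lemma}\label{step}
Let $\nu$ be shift-invariant and $m$-dependent, and let $q_0\ge2$. For every sufficiently large power of two $L$ there is a shift-invariant measure $\nu'$ such that
\begin{enumerate}
\item[(a)] $\nu'$ is $32L$-dependent;
\item[(b)] for $1\le q\le q_0$, the measures $\nu$ and $\nu'$ have the same marginal on any union of $q$ intervals of length at most $L/(4q)$;
\item[(c)] $\supp\nu'\subset\supp\nu$ and $h(\nu')\le\frac34h(\nu)+1/q_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a power of two $N\ge12q_0$, and let $L\ge2mN$. Let $\rho$ be the law of a word of length $L/N-m$ under $\nu$, and let $W$ be its support. Consider the probability vectors on $W^N$ whose marginal on every set of $N/2$ coordinates is $\rho^{\otimes N/2}$. They form a non-empty polytope, cut out of the non-negative orthant by at most $2^N|W|^{N/2}$ linear equations. So a vertex $\pi$ of this polytope has at most $2^N|W|^{N/2}$ non-zero entries.

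Let $\cM$ be as in Lemma \ref{markers}. To each $u\in\cM$ attach the $N$ \emph{blocks}
\[
[u+(i-1)L/N+m,\ u+iL/N),\qquad 1\le i\le N .
\]
Any two blocks, of the same or of different markers, are separated by at least $m$ sites. So under $\nu$ the words on them are independent with law $\rho$. Let $D_u(x)$ be the density $\pi/\rho^{\otimes N}$ evaluated at the words of $x$ on the blocks of $u$. For a function $\phi$ of finitely many coordinates, define
\[
\int\phi\,d\nu_\cM=\int\phi\prod_{u\in\cM,\ |u|\le R}D_u\,d\nu\qquad(R\text{ large}).
\]
A distant factor $D_u$ has mean $1$ and is independent of the rest of the integrand, so the value does not depend on $R$. This defines a probability measure $\nu_\cM$ with support in $\supp\nu$. Its average $\nu'$ over $\cM$ is shift-invariant.

(a) Let $\phi$ depend on coordinates in $(-\infty,a)$ and $\psi$ on coordinates in $[a+32L,\infty)$. Only markers $u<a$ matter for $\phi$, and only markers $u\ge a+30L$ matter for $\psi$. The two corresponding integrands are independent under $\nu$, so $\nu_\cM(\phi\psi)=\nu_\cM(\phi)\nu_\cM(\psi)$. The two factors on the right are independent functions of $\cM$. Averaging over $\cM$ gives (a).

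(b) Let $V$ be such a union. Call a block \emph{near} if fewer than $m$ sites separate it from $V$. Each marker has at most $q(N/(4q)+3)\le N/2$ near blocks. The other blocks are independent of each other, and jointly independent of $V$ and the near blocks. Integrating them out replaces each $D_u$ by the density of a marginal of $\pi$ on at most $N/2$ coordinates, and this density is $1$. So $\nu_\cM$ and $\nu$ agree on $V$.

(c) Write $h=h(\nu)$ and fix $\delta>0$. The support of $\nu$ has at most $C_\delta e^{(h+\delta)n}$ words of length $n$. Up to two end pieces of bounded length, a word in $\supp\nu'$ is a concatenation of pieces running from one marker to the next. Such a piece is specified by its length $g\in[L,2L)$, an element of $\supp\pi$, the $Nm$ symbols preceding the blocks, and a word of length $g-L$ in $\supp\nu$. For each $g$, the logarithm of the number of possibilities is at most
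\[
(h+\delta)\big(L/2+g-L\big)+C\le\tfrac34(h+\delta)g+C,
\]
where $C$ does not depend on $L$. Hence $h(\nu')\le\frac34(h+\delta)+O(L^{-1}\log L)$, which gives (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{symb}]
Let $\nu_1$ be the uniform Bernoulli measure. For $j\ge2$, obtain $\nu_j$ from $\nu_{j-1}$ by Lemma \ref{step}, with $q_0=j$ and $L=L_j$, where $L_j$ is strictly increasing. By (b), each finite marginal of $\nu_j$ is eventually constant. So there is a limit $\nu$, and $\nu(x_0=1)=1/2$. By (c), $\supp\nu\subset\supp\nu_j$ for all $j$, and $h(\nu_j)\to0$. Thus $h(\nu)=0$.

Given $q$ intervals of length at most $a$, let $j\ge q$ be the least index with $a\le L_{j+1}/(4q)$. By (b), $\nu$ and $\nu_j$ agree on the union of the intervals. By (a), the intervals are independent under $\nu_j$ if they are separated by $32L_j$ sites. Either $j=q$ or $L_j<4qa$, so $K_q=\max(32L_q,128q)$ works.
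\end{proof}

\subsection{Smooth realization}

\begin{proof}[Proof of Theorem \ref{example}]
Let $g$ be Smale's horseshoe diffeomorphism of $S^2$, which is smoothly isotopic to the identity. Let $\iota:\{\pm1\}^\Z\to S^2$ be the coding of the horseshoe, and put $K=\iota(\supp\nu)$. Choose a smooth loop of diffeomorphisms $g_t$, $t\in\R/\Z$, with $g_0=g$ and $g_{1/2}=\mathrm{id}$. Choose a $C^\infty$ function $\beta\ge0$ on $S^2\times\R/\Z$ whose zero set is exactly
\[
Z=(K\times\{0\})\cup(S^2\times\{1/2\}).
\]
For small $\delta>0$,
\[
F(x,t)=\big(g_t(x),\ t+\delta\beta(x,t)\big)
\]
is a diffeomorphism, and no orbit crosses the level $t=1/2$. The coordinate $t\in(-1/2,1/2)$ does not decrease along orbits, and it strictly increases off $Z$. So every invariant measure is carried by $Z$. The map $F$ is the identity on $S^2\times\{1/2\}$, and on $K\times\{0\}$ it is conjugate to the shift on $\supp\nu$. By the variational principle, $F$ has zero topological entropy.

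Let $\mu$ be the image of $\nu$ on $K\times\{0\}$. Sequences that agree on $[-j,j]$ have images under $\iota$ at distance $O(e^{-cj})$. So a $C^1$ function $\phi$, read in the coding, is within $O(e^{-cj}\|\phi\|_{C^1})$ of a function of $x_{[-j,j]}$. If $(K_q+1)(2j+1)\le\min_i(n_{i+1}-n_i)$, the approximations of $\phi_1\circ F^{n_1},\dots,\phi_q\circ F^{n_q}$ are independent, by Proposition \ref{symb}. Taking the largest such $j$ gives the required estimate. Finally, $\mu$ is mixing and is not a point mass, so it has no atoms.
\end{proof}

\begin{remark}
\normalfont A variant shows that, for singular measures, exponential mixing does not imply exponential mixing of order three; compare \cite[Question 1.5]{DKRH}. After each application of Lemma \ref{step}, perform one more step of the same kind, with a new and much larger $L$ and with
\[
D_u=1+x_ux_{u+L/4}x_{u+L/2}.
\]
The proofs of (a), and of (b) for $q\le2$, are unchanged, and the support does not grow. So the limit is still exponentially mixing with zero entropy, and its coordinates are pairwise independent at every stage. After the extra step, the mean of $x_0x_{L/4}x_{L/2}$ is the probability that $0\in\cM$, which is at least $1/(2L)$. Later steps preserve this value by (b). Since $x_0$ is the restriction of a smooth function to the horseshoe, triple correlations do not decay exponentially.
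\end{remark}

\begin{thebibliography}{DKRH}

\bibitem[BP]{BP} L. Barreira, Ya. Pesin, \emph{Nonuniform hyperbolicity}, Encyclopedia Math. Appl. 115, Cambridge Univ. Press, 2007.

\bibitem[Ber]{Ber} H. Berbee, \emph{Periodicity and absolute regularity}, Israel J. Math. 55 (1986), 289--304.

\bibitem[Bra]{Bra} R. C. Bradley, \emph{On the strong mixing and weak Bernoulli conditions}, Z. Wahrsch. Verw. Gebiete 51 (1980), 49--54.

\bibitem[DDKN]{DDKN} D. Dolgopyat, C. Dong, A. Kanigowski, P. N\'andori, \emph{Flexibility of statistical properties for smooth systems satisfying the central limit theorem}, Invent. Math. 230 (2022).

\bibitem[DKRH]{DKRH} D. Dolgopyat, A. Kanigowski, F. Rodriguez Hertz, \emph{Exponential mixing implies Bernoulli}, Ann. of Math. 199 (2024); arXiv:2106.03147.

\bibitem[DQ]{DQ} C. Dong, Q. Qiao, \emph{Bernoulli property for skew products of exponentially mixing systems over Anosov bases}, arXiv:2610.26018.

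\bibitem[Dou]{Dou} M. Doucette, \emph{The Bernoulli property for $PSL_2\R$ skew products over exponentially mixing base}, arXiv:2609.08017.

\bibitem[Fla]{Fla} L. Flaminio, \emph{Mixing $k$-fold independent processes of zero entropy}, Proc. Amer. Math. Soc. 118 (1993), 1263--1269.

\bibitem[HL]{HL} A. E. Holroyd, T. M. Liggett, \emph{Finitely dependent coloring}, Forum Math. Pi 4 (2016), e9.

\bibitem[Kat]{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980), 137--173.

\bibitem[KM]{KM} D. Kleinbock, G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. Ser. 2, 171 (1996), 141--172.

\bibitem[Led]{Led} F. Ledrappier, \emph{Propri\'et\'es ergodiques des mesures de Sina\"\i}, Publ. Math. IH\'ES 59 (1984), 163--188.

\bibitem[LS]{LS} F. Ledrappier, J.-M. Strelcyn, \emph{A proof of the estimation from below in Pesin's entropy formula}, Ergodic Theory Dynam. Systems 2 (1982), 203--219.

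\bibitem[Mal]{Mal} A. Maldonado, \emph{Exponentially mixing SRB measures are Bernoulli}, arXiv:2504.04044.

\bibitem[Mar]{Mar} K. Marton, \emph{A simple proof of the blowing-up lemma}, IEEE Trans. Inform. Theory 32 (1986), 445--446.

\bibitem[Orn]{Orn} D. Ornstein, \emph{Ergodic theory, randomness, and dynamical systems}, Yale Univ. Press, 1974.

\bibitem[OW]{OW} D. Ornstein, B. Weiss, \emph{Geodesic flows are Bernoullian}, Israel J. Math. 14 (1973), 184--198.

\bibitem[Pes]{Pes} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977), no. 4, 55--114.

\end{thebibliography}
\end{document}
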